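\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\cH}{\mathcal H}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\EE}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\tiso}{\tau_{\mathrm{iso}}}
\newcommand{\tpm}{\tau_{\mathrm{pm}}}
\newcommand{\tlin}{\tau_{\mathrm{lin}}}
\newcommand{\tst}{\tau_{\mathrm{st}}}

\begin{document}

\title{Hitting times for perfect matchings in Dirac hypergraphs}
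\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fix $k\ge3$. For $1\le d<k$ and $n\in k\mathbb N$, write $m_d(k,n)$ for the smallest minimum $d$-degree that forces a perfect matching in a $k$-uniform hypergraph $\cH$ on $n$ vertices. We reveal the edges of $\cH$ in random order. We show that if $\delta_{k-1}(\cH)\ge m_{k-1}(k,n)$, then a.a.s.\ a perfect matching appears at the very step at which the last isolated vertex disappears. The same holds for every $d$ if $\delta_d(\cH)\ge m_d(k,n)+n^{k-d-\beta}$, where $\beta=\beta(k)>0$. This sharpens the threshold results of Kang, Kelly, K\"uhn, Osthus, and Pfenninger and of Pham, Sah, Sawhney, and Simkin, and extends Kahn's hitting time theorem for Shamir's problem. For $d\le k-2$ the statement fails under the exact condition $\delta_d(\cH)\ge m_d(k,n)$. We determine the hitting time there too: a.a.s.\ a perfect matching appears as soon as its defining linear system has both a non-negative solution and an integer solution.
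\end{abstract}

\maketitle

\section{Introduction}

A \emph{$k$-graph} is a hypergraph all of whose edges have $k$ vertices, and a \emph{perfect matching} is a set of edges that partitions the vertex set. Perfect matchings are guaranteed by large minimum degree, and they are likely in random $k$-graphs of quite small density. Robustness results combine the two facts by passing to a random subgraph of a $k$-graph of large minimum degree. The known results of this kind find the threshold up to an unspecified constant factor. In this paper we find the exact moment at which a perfect matching appears. Throughout, $k\ge3$ is fixed and the number $n$ of vertices is divisible by $k$.

\subsection{Perfect matchings in Dirac hypergraphs}

For $1\le d\le k-1$, let $\delta_d(\cH)$ be the least number of edges of $\cH$ containing a given set of $d$ vertices. Let $m_d(k,n)$ be the least $m$ such that $\delta_d(\cH)\ge m$ forces a perfect matching in an $n$-vertex $k$-graph $\cH$.

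There are two standard obstructions. The \emph{space barrier} consists of all $k$-sets meeting a set of $n/k-1$ vertices. It shows that
\begin{equation}\label{eq:space}
m_d(k,n)-1\ge\binom{n-d}{k-d}-\binom{n-n/k+1-d}{k-d}.
\end{equation}
A \emph{parity barrier} consists of all $k$-sets $e$ with $|e\cap A|\equiv i\pmod 2$, where $|A|\not\equiv in/k\pmod2$. Together they give
\begin{equation}\label{eq:lower}
m_d(k,n)\ge\big(\max\{1/2,\sigma\}-o(1)\big)\binom n{k-d},\qquad\text{where }\sigma:=1-(1-1/k)^{k-d}.
\end{equation}
R\"odl, Ruci\'nski, and Szemer\'edi~\cite{RRS} determined $m_{k-1}(k,n)=n/2-O(1)$ exactly for large $n$, and Treglown and Zhao~\cite{TZ} settled the range $d\ge k/2$. Following the proof of Feige's conjecture~\cite{FHWYZZ,NW}, Han, Lu, Wang, and Yuan~\cite{HLWY} showed that for every $d$ and large $n$ one of these barriers is extremal. Our proofs use only the lower bounds that the barriers provide.

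\subsection{Perfect matchings in random hypergraphs}

Let $\cH_p$ be obtained from $\cH$ by keeping each edge independently with probability $p$. The \emph{random process on $\cH$} starts with the empty $k$-graph on $V(\cH)$ and adds the edges of $\cH$ one at a time in uniformly random order. Let $\tiso$ be the first time at which no vertex is isolated, and let $\tpm$ be the first time at which there is a perfect matching. Clearly $\tiso\le\tpm$.

For complete $\cH$, locating the threshold is Shamir's problem. Johansson, Kahn, and Vu~\cite{JKV} showed that it has order $\log n/n^{k-1}$. Kahn found the sharp threshold~\cite{Kahn23} and proved that $\tpm=\tiso$ asymptotically almost surely (a.a.s.)~\cite{Kahn22}.

\subsection{Hitting time versions of Dirac-type theorems}

Krivelevich, Lee, and Sudakov~\cite{KLS} proved a robust form of Dirac's theorem. Hitting time results for dense host \emph{graphs} were obtained by Johansson~\cite{Joh}, by Alon and Krivelevich~\cite{AK}, and by Glebov, Luria, and Simkin~\cite{GLS}.

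For hypergraphs, the main theorem of Kang, Kelly, K\"uhn, Osthus, and Pfenninger~\cite{KKKOP} states that if $\delta_{k-1}(\cH)\ge m_{k-1}(k,n)$ and $p\ge C\log n/n^{k-1}$ for a large constant $C$, then a.a.s.\ $\cH_p$ has a perfect matching. They, and independently Pham, Sah, Sawhney, and Simkin~\cite{PSSS}, reached the same conclusion when $\delta_d(\cH)\ge m_d(k,n)+\gamma n^{k-d}$, with $C$ depending on $\gamma$. See~\cite{HZ,JLS,KMP} for extensions to other structures and degree conditions. These proofs construct spread measures and apply the theorem of Frankston, Kahn, Narayanan, and Park~\cite{FKNP}, which loses a constant factor. To our knowledge, neither the sharp threshold nor the hitting time was known in these settings. Our first result gives both.

\begin{theorem}\label{thm:iso}
For every $k\ge3$ there is $\beta>0$ with the following property. Let $\cH$ be a $k$-graph on $n\in k\mathbb N$ vertices such that
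\begin{enumerate}[label=\upshape(\roman*)]
\item $\delta_{k-1}(\cH)\ge m_{k-1}(k,n)$, or
\item $\delta_d(\cH)\ge m_d(k,n)+n^{k-d-\beta}$ for some $1\le d\le k-1$.
\end{enumerate}
Then a.a.s.\ $\tpm=\tiso$ in the random process on $\cH$.
\end{theorem}

\begin{corollary}\label{cor:prob}
For $\cH$ as in Theorem~\ref{thm:iso} and any $p=p(n)\in[0,1]$,
\[
\PP[\cH_p\text{ has a perfect matching}]=\exp\Big(-\sum_{v\in V(\cH)}(1-p)^{\deg(v)}\Big)+o(1).
\]
\end{corollary}

In particular, the main theorem of~\cite{KKKOP} holds as soon as $p\ge 2(k-1)!\,(\log n+\omega(1))/n^{k-1}$. The constant $2(k-1)!$ is optimal, as an extremal parity barrier with $O(n^{k-1})$ added edges shows.

\subsection{The exact degree condition for every $d$}

It is natural to ask whether the extra term in Theorem~\ref{thm:iso}(ii) can be dropped. For $d\le k-2$ it cannot. Take a $k$-graph with minimum $d$-degree $m_d(k,n)-1$ and no perfect matching, and let $1\le h\le\binom{n-d}{k-d}-m_d(k,n)+1$. Adding at most $h\binom nd$ edges produces $\cH$ with $\delta_d(\cH)\ge m_d(k,n)-1+h$, and every perfect matching of $\cH$ uses an added edge. So if $p\le1/2$ and $phn^d=O(1)$, then $\cH_p$ has no perfect matching with probability $\Omega(1)$. For $h=1$ and $d\le k-2$, this persists long after the isolated vertices have disappeared.

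The correct statement takes the two barriers into account. A perfect matching of $\cG$ is a non-negative integer solution of
\begin{equation}\label{eq:system}
\sum_{e\in\cG:\,v\in e}y_e=1\qquad\text{for all }v\in V(\cG).
\end{equation}
A space barrier has no non-negative real solution, a parity barrier has no integer solution, and an isolated vertex rules out both. Let $\tlin$ be the first time in the random process at which \eqref{eq:system} has a non-negative real solution and also has a (possibly different) integer solution. Both conditions can be tested in polynomial time, and $\tiso\le\tlin\le\tpm$. Our main result is the following.

\begin{theorem}\label{thm:main}
Let $k\ge3$ and $1\le d\le k-1$. If $\cH$ is a $k$-graph on $n\in k\mathbb N$ vertices with $\delta_d(\cH)\ge m_d(k,n)$, then a.a.s.\ $\tpm=\tlin$ in the random process on $\cH$.
\end{theorem}

The proof also gives the optimal trade-off between the density and the excess degree.

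\begin{theorem}\label{thm:tradeoff}
For every $k\ge3$ there is $C>0$ with the following property. Let $1\le d\le k-1$ and $h=h(n)\ge1$, and let $\cH$ be a $k$-graph on $n\in k\mathbb N$ vertices with $\delta_d(\cH)\ge m_d(k,n)-1+h$. If $p\ge C\log n/n^{k-1}$ and $phn^d\to\infty$, then a.a.s.\ $\cH_p$ has a perfect matching.
\end{theorem}

The example above shows that the second condition on $p$ is needed, and isolated vertices show that the first is needed up to the value of $C$. We do not treat the case $k\nmid n$, which is also considered in~\cite{KKKOP}.

\subsection{Notation}

We identify a hypergraph with its edge set, and write $V$ for its vertex set and $N:=n/k$. The \emph{link} $L(v)$ consists of the sets $e\setminus\{v\}$ with $v\in e\in\cH$. We write $\cG-Z$ for the subgraph induced on $V\setminus Z$. The number of perfect matchings of $\cG$ is $\Phi(\cG)$, where parallel edges are regarded as distinct. A \emph{$j$-matching} is an ordered tuple of $j$ disjoint edges. A \emph{cycle} is a cycle in the vertex--edge incidence graph, and two vertices are adjacent if they share an edge. For a real number $a$ we put $a^\pm:=\max\{\pm a,0\}$.

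Asymptotic statements refer to a sequence of hypergraphs with $n\to\infty$, and are uniform over the vertices, edges and bounded sets involved. To prove that something holds a.a.s.\ for every sequence, it suffices to find in every sequence a subsequence along which it holds. We therefore pass to subsequences freely.

\subsection{Proof outline}

We first introduce \emph{hosts}. These are dense $k$-graphs with a bounded, nearly perfect fractional matching and with many absorbers in the sense of~\cite{RRS}. Section~\ref{sec:hosts} counts their perfect matchings using a weighted random greedy process, an idea used by Kwan, Safavi, and Wang~\cite{KSW}.

The central step is Theorem~\ref{thm:out}: if each vertex of a host picks $\eps\log n$ random edges, then a.a.s.\ there is a perfect matching. Here $\eps>0$ is arbitrary, so we can afford to discard most edges of the process in order to regularise the degrees. Devlin and Kahn~\cite{DK} used such ``out'' models for the hitting time of fractional matchings in the complete $k$-graph.

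The proof of Theorem~\ref{thm:out} follows the strategy of~\cite{JKV,Kahn22,Kahn23}. We delete random edges and show that no edge ever lies in a large fraction of the perfect matchings. The use of entropy, resampling and vertex links comes from those papers. Le\'on and Liu~\cite{LL} recently adapted the strategy to loose Hamilton cycles in the complete hypergraph, with a variance bound like our Lemma~\ref{lem:entropy}(ii). In an incomplete host, resampling only gives information about edges of the host, and we use absorbers to transfer it to other vertex sets. We also give every random edge an owner, which makes conditioning on degrees simple. Kahn's theorems are not used.

Section~\ref{sec:structure} finds a spanning host in every $\cH$ with $\delta_d(\cH)\ge m_d(k,n)$. Section~\ref{sec:process} shows that at time $\tlin$ there is a small matching that covers the vertices of low degree and repairs any parity or space imbalance. Theorem~\ref{thm:out} then completes it.

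\section{Tools}

\subsection{Concentration inequalities}

If $X$ is binomial or Poisson with mean $\mu$, the Chernoff bounds state that
\[
\PP[X\le\mu/2]\le e^{-\mu/8},\qquad \PP[|X-\mu|\ge\delta\mu]\le2e^{-\delta^2\mu/3},\qquad\PP[X\ge a]\le(e\mu/a)^a
\]
for $0<\delta\le1$ and $a>0$. We also use McDiarmid's bounded differences inequality, and Harris's inequality that an increasing and a decreasing event in a product space are negatively correlated.

\subsection{Entropy}

Put $\eps_n:=(\log n)^{-1/4}$ and
\[
\Psi(D):=(De^{1-k})^N.
\]
A $k$-uniform multigraph $\cG$ on $n$ vertices is \emph{$D$-tame} if $|\cG|=(1\pm\eps_n)DN$ and, for every family of at most $kn$ pairs of vertices, at most $\eps_nDN$ edges contain a pair from the family. The next lemma is a stability form of the entropy bound for perfect matchings; compare~\cite{Kahn23,Luria}.

\begin{lemma}\label{lem:entropy}
Let $D\to\infty$ with $D\le n^k$, let $\cG$ be $D$-tame, and let $Z$ be a set of $O(1)$ vertices with $\Phi(\cG-Z)\ge e^{-o(n)}\Psi(D)$.
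\begin{enumerate}[label=\upshape(\roman*)]
\item All but $o(Dn)$ edges $e$ of $\cG-Z$ satisfy $\Phi(\cG-(Z\cup e))\ge\Phi(\cG-Z)/(2D)$.
\item Let $C>0$ be fixed, and obtain $\cG'$ by deleting each edge of $\cG$ independently with probability $C/n$. Then a.a.s.\ $\Phi(\cG'-Z)\ge e^{-C}\Phi(\cG-Z)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $M$ be a uniformly random perfect matching of $\cG-Z$, let $N'=N-O(1)$ be its size, and put $\mu_e:=\PP[e\in M]$. Sums over $e$ run over $\cG-Z$. We show that
\begin{equation}\label{eq:flat}
\sum_e|\mu_e-1/D|=o(n).
\end{equation}
Fix $0<\lambda<1/2$. Put $y_e:=1+\lambda\,\mathrm{sign}(\mu_e-1/D)$ and $Y:=DN+\sum_e(y_e-1)$. Then $Y\ge DN/3$ and $\sum_ey_e\le(1+o(1))Y$.

Order $M$ at random as $e_1,\dots,e_{N'}$, and let $Y_i$ be the total $y$-weight of the edges of $\cG-Z$ disjoint from $e_1,\dots,e_i$. Given $M$, all but $o(DN)$ edges meet $k$ different edges of $M$, by tameness. Each such edge is counted in $Y_i$ with probability at most $(1-i/N')^k$. Writing $\mathrm{Ent}$ for entropy, Jensen's inequality gives
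\[
\mathrm{Ent}(e_{i+1}\mid e_1,\dots,e_i)+\EE\log y_{e_{i+1}}\le\EE\log Y_i\le\log Y+\log\big((1-i/N')^k+o(1)\big).
\]
Summing over $0\le i<N'$, we obtain
\[
\log\Phi(\cG-Z)+\log N'!+\sum_e\mu_e\log y_e\le N'\log Y-kN+o(n).
\]
By the assumed bound on $\Phi(\cG-Z)$ and Stirling's formula,
\[
\sum_e\mu_e\log y_e\le N'\log\frac Y{DN}+o(n)\le\sum_e\frac{y_e-1}D+o(n).
\]
Since $\log y_e\ge y_e-1-\lambda^2$, this gives $\sum_e|\mu_e-1/D|\le\lambda N+o(n)$. As $\lambda$ is arbitrary, \eqref{eq:flat} follows, and with it (i).

For (ii), let $M'$ be an independent copy of $M$. By \eqref{eq:flat},
\[
\EE|M\cap M'|=\sum_e\mu_e^2\le N/D+o(n)=o(n).
\]
The variable $X:=\Phi(\cG'-Z)/\Phi(\cG-Z)$ has mean $(1-C/n)^{N'}=e^{-C/k}+o(1)$. Moreover, $\EE X^2/(\EE X)^2=\EE(1-C/n)^{-|M\cap M'|}=1+o(1)$. Now apply Chebyshev's inequality.
\end{proof}

\subsection{Feige's inequality}

We need the following theorem of Fu, Han, Wang, Yan, Zhang, and Zhou. See also Nie and Wei~\cite{NW}, and the short proof in~\cite[Theorem~2]{MS}.

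\begin{theorem}[\cite{FHWYZZ}]\label{thm:feige}
Let $1\le d\le k-1$, and let $X_1,\dots,X_{k-d}$ be independent non-negative random variables with means at most $1$. Then $\PP[X_1+\dots+X_{k-d}\ge k]\le\sigma$.
\end{theorem}

\begin{lemma}\label{lem:equality}
If the $X_i$ are identically distributed and equality holds in Theorem~\ref{thm:feige}, then $X_1=k$ with probability $1/k$ and $X_1=0$ otherwise.
\end{lemma}

\begin{proof}
Put $m:=k-d$. We have $\EE X_1=1$, as otherwise replacing $X_1$ by $k$ with small probability would contradict Theorem~\ref{thm:feige}. Hence the law of $X_1$ is a mixture of laws with mean $1$ supported on at most two points. As a function of the laws of the $m$ summands, $\PP[\sum X_i\ge k]$ is upper semicontinuous, is at most $\sigma$, and has average $\sigma$ under the mixture. So it equals $\sigma$ at $(\nu,\dots,\nu)$ for every $\nu$ in the support of the mixing measure. We may therefore assume that $X_1$ takes two values $a<1<b$.

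Let $j\in\{1,\dots,m\}$ be least with $jb+(m-j)a\ge k$. Then
\[
\PP[X_1=b]=\frac{1-a}{b-a}\le\frac{j(1-a)}{k-ma}\le\frac jk,
\]
and the last inequality is strict if $a>0$. Thus $\sigma\le g(j):=\PP[\mathrm{Bin}(m,j/k)\ge j]$, with strict inequality if $a>0$. Since $g(1)=\sigma$, it suffices to show that $g$ is strictly decreasing. For $1\le j<m$ and $u:=j/k$,
\[
g(j+1)-g(j)=\binom mj\Big((m-j)\int_u^{u+1/k}t^j(1-t)^{m-j-1}\,dt-u^j(1-u)^{m-j}\Big).
\]
The function $t^j(1-t)^{k-j}$ has its unique maximum on $[0,1]$ at $u$. So the integral is less than
\[
u^j(1-u)^{k-j}\int_u^{u+1/k}\frac{dt}{(1-t)^{d+1}}=\frac{u^j(1-u)^{m-j}}d\Big(\Big(1-\frac1{k-j}\Big)^{-d}-1\Big)\le\frac{u^j(1-u)^{m-j}}{m-j},
\]
where the last step is Bernoulli's inequality.
\end{proof}

\section{Hosts and absorption}\label{sec:hosts}

\subsection{Hosts}

A \emph{rule} declares certain subsets of $V$ to be \emph{balanced}. It is specified by a partition of $V$ into two \emph{classes} $A$ and $B$, and is of one of two kinds.
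\begin{itemize}
\item For a \emph{parity rule} we fix $i\in\{0,1\}$. A set $Z$ is balanced if $k$ divides $|Z|$ and $|Z\cap A|\equiv i|Z|/k\pmod2$. The case $A=\varnothing$, $i=0$ is the \emph{trivial rule}.
\item For a \emph{space rule}, $Z$ is balanced if $|Z\cap A|=|Z|/k$.
\end{itemize}
Disjoint unions of balanced sets are balanced, and so is the difference of two nested balanced sets. Also,
\begin{equation}\label{eq:subsets}
\text{a balanced set of size $kj$, with $j\ge2$ even, has $\Omega(j^{2k})$ balanced subsets of size $2k$.}
\end{equation}
This is clear for a space rule and for $j=2$. Otherwise, take the $2k$-subsets of the larger class.

\begin{definition}[Host]
An $n$-vertex $k$-graph $\cF$ with a rule and edge weights $x_e$ is a \emph{host} if the following hold for some constants $c\in(0,1)$ and $r\in\mathbb N$.
\begin{enumerate}[label=(H\arabic*)]
\item Every edge $e$ is balanced and satisfies $c\le n^{k-1}x_e\le1/c$.
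\item The sums $x(v):=\sum_{e\ni v}x_e$ satisfy $x(v)\ge c$ for all $v$, and $\sum_v|x(v)-1|=o(n)$.
\item Every balanced set $Z$ with $0<|Z|\le k^2$ has $\Omega(n^{kr})$ \emph{absorbers}. An absorber is an $r$-matching $M$ in $\cF-Z$ such that $\cF[Z\cup V(M)]$ has a perfect matching.
\end{enumerate}
\end{definition}

Note that $x(v)\le1/c$, and that deleting $o(n)$ vertices from a host leaves a host. We write $\pi$ for the distribution on $\cF$ proportional to $x$, and $\pi_v$ for $\pi$ conditioned on containing $v$.

\subsection{Counting perfect matchings}

The \emph{weight} of a matching $M$ is $\prod_{e\in M}x_e$.

\begin{lemma}\label{lem:count}
If $\cF$ is a host and $V$ is balanced, then the perfect matchings of $\cF$ have total weight at least $\exp(-(k-1)N-o(n))$.
\end{lemma}

\begin{proof}
Fix a small $\gamma>0$. Let $j_0$ be the largest even integer with $j_0\le\gamma N$, and put $I:=N-j_0$. Draw edges independently from $\pi$, and keep each one that is disjoint from those kept so far. Let $U_i$ be the uncovered set after $i$ edges have been kept, and let $X_i$ be the sum of the weights of the edges inside $U_i$. Put $u_i:=1-i/N$.

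\emph{Step 1: a.a.s.\ $X_i\ge(1-\gamma)Nu_i^k$ for all $i<I$.} In this step, implicit constants may depend on $\gamma$. For every $v\in V$, let $x_i(v)$ be the sum of $x_e$ over the edges $e\ni v$ with $e\setminus\{v\}\subseteq U_i$. Put
\[
a_i(v):=x_i(v)-u_i^{k-1},\qquad Q_i:=\sum_va_i(v)^2,\qquad E_i:=\sum_v|a_i(v)|\le\sqrt{nQ_i}.
\]
Then $Q_0=o(n)$ and $X_i=Nu_i^k\pm E_i$. So it suffices to show that a.a.s.\ $Q_i\le\delta n$ for all $i<I$, where $\delta=\delta(\gamma)>0$ is small.

Suppose that $Q_i\le\delta n$. The next kept edge covers $w\in U_i$ with probability $q_w=x_i(w)/X_i$, and
\[
\sum_{w\in U_i}|q_w-1/(Nu_i)|=O(E_i/n).
\]
Among the edges counted by $x_i(v)$, those containing a given $w\ne v$ contribute $O(1/n)$, and these contributions sum over $w$ to $(k-1)x_i(v)$. Those containing two given further vertices contribute $O(n^{-2})$. Hence $x_{i+1}(v)-x_i(v)$ is always $O(1/n)$, and has conditional mean
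\[
-\frac{(k-1)x_i(v)}{Nu_i}+O\Big(\frac{E_i+1}{n^2}\Big).
\]
Therefore $a_{i+1}(v)-a_i(v)$ is $O(1/n)$ and has conditional mean $O(|a_i(v)|/n+(E_i+1)/n^2)$. It follows that $Q_{i+1}-Q_i$ has conditional mean $O((Q_i+1)/n)$. Stop when $i=I$ or $Q_i>\delta n$. The stopped value of $Q_i+1$ has mean at most $(1+O(1/n))^N(Q_0+1)=o(n)$, and Markov's inequality completes the step.

\emph{Step 2: absorbers.} Consider the first $\lceil\alpha n\rceil$ draws, where $\alpha>0$ is small and independent of $\gamma$. By (H1) and (H3), an $r$-tuple of draws is an absorber for a given balanced $2k$-set with probability at least some constant $c_1>0$. By McDiarmid's inequality, a.a.s.\ every such set has at least $c_1(\alpha n)^r/2$ absorbers among these draws. Each of these draws is rejected with conditional probability $O(\alpha)$, so a.a.s.\ $O(\alpha^2n)$ are rejected. If $\alpha$ is small, then at least $c_2n^r$ absorbers remain for each set, where $c_2:=c_1\alpha^r/4$.

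\emph{Step 3: counting.} For even $j\le j_0$, let $\cM_j$ be the set of matchings of size $N-j$ that contain at least $c_2n^r-r^2(j_0-j)n^{r-1}$ absorbers for every balanced $2k$-set. Let $W_j$ be their total weight. The probability that the first $I$ kept edges form a given sequence is its weight divided by $\prod_{i<I}X_i$. So Steps 1 and 2 give
\[
W_{j_0}\ge\frac1{2\,I!}\prod_{i<I}(1-\gamma)Nu_i^k\ge\exp\big(-(k-1)N-O(\gamma n)\big).
\]
Let $M\in\cM_j$ with $j\ge2$. By \eqref{eq:subsets}, there are $\Omega(j^{2k})$ uncovered balanced $2k$-sets. For small $\gamma$, each has at least $c_2n^r/2$ absorbers in $M$. Using one of them replaces $r$ edges by $r+2$ edges. This yields a member of $\cM_{j-2}$ and multiplies the weight by $\Omega(n^{2-2k})$. Each member of $\cM_{j-2}$ arises in $O(n^{r+2})$ ways. Hence $W_{j-2}\ge\Omega((j/n)^{2k})W_j$, with a constant independent of $\gamma$. Thus $W_0\ge W_{j_0}\exp(-O(\gamma\log(1/\gamma))n)$, and $\gamma$ was arbitrary.
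\end{proof}

\section{Perfect matchings in random subgraphs of hosts}

\begin{theorem}\label{thm:out}
Let $\eps>0$, and let $\cF$ be a host whose vertex set is balanced. Suppose that each vertex $v$ draws $\lceil\eps\log n\rceil$ edges from $\pi_v$, all draws being independent. Then a.a.s.\ the drawn edges contain a perfect matching.
\end{theorem}

\subsection{A Poisson model}

Rescale the weights by a factor $1+o(1)$ so that $\sum_ex_e=N$. Decrease $c$ so that (H1) and (H2) still hold and the number of absorbers in (H3) is at least $cn^{kr}$.

For each pair $v\in e\in\cF$, run an independent Poisson process of rate $x_e/k$. Each arrival is a \emph{copy} of $e$ \emph{owned} by $v$. Let $\cG_D$ be the multigraph of copies that arrive by time $D$. For a small constant $\alpha>0$, put
\[
D_0:=\alpha\log n,\qquad D_1:=n^k,\qquad\ell:=cD_0/(2k).
\]
The numbers of copies in $\cG_{D_0}$ owned by the various vertices are independent Poisson variables with means between $2\ell$ and $D_0/c$. Let $\cL$ be the event that all these numbers are at least $\ell$. Then $\PP[\cL]=(1-o(1))^n=e^{-o(n)}$. Put $\QQ:=\PP[\,\cdot\mid\cL]$.

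Under $\QQ$, given all owners and arrival times, the copies are independent, and a copy owned by $v$ has law $\pi_v$. If $\alpha$ is small enough, then by the Chernoff bounds $\QQ$-a.a.s.\ no vertex owns more than $\eps\log n$ copies in $\cG_{D_0}$. So it suffices to prove that $\QQ$-a.a.s.\ $\Phi(\cG_{D_0})>0$.

An event holds \emph{with very high probability} (w.v.h.p.) if it fails with $\QQ$-probability $O(n^{-a})$ for every fixed $a$, uniformly in $D\in[D_0,D_1]$. For example, $\cG_D$ is $D$-tame w.v.h.p. Indeed, under $\PP$ its size is Poisson with mean $DN$, and the number of copies containing one of $kn$ given pairs is Poisson with mean $O(D)$. The Chernoff bounds and a union bound over the $n^{O(n)}$ families of pairs show that tameness fails with $\PP$-probability $e^{-\omega(n)}$, which is negligible compared with $\PP[\cL]$.

\subsection{No edge lies in many perfect matchings}

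Fix $D\in[D_0,D_1]$, and write $\cG:=\cG_D$ and $\phi(Z):=\Phi(\cG-Z)$. Let $\eta=\eta(n)\to0$ with $\eta n\ge\log^2n$. Call a number $X$ \emph{large} if $X\ge e^{-\eta n}\Psi(D)$. The next two lemmas hold for every such $\eta$. If $X$ is large, then $n^{-O(1)}X$ is large with respect to $2\eta$.

\begin{lemma}\label{lem:compare}
Fix $j,b\in\mathbb N$ and $\delta\in(0,1)$. W.v.h.p.\ the following hold for all sets $Z$ with $|Z|\le b$ and all large $X$.
\begin{enumerate}[label=\upshape(\roman*)]
\item If $\phi(Z)\ge X$, then all but at most $\delta n^{kj}$ of the $j$-matchings $M$ in $\cF-Z$ satisfy $\phi(Z\cup V(M))\ge D^{-j-\delta}X$.
\item If at least $\delta n^{kj}$ of the $j$-matchings $M$ in $\cF-Z$ satisfy $\phi(Z\cup V(M))\ge X$, then $\phi(Z)\ge D^{j-\delta}X$.
\end{enumerate}
\end{lemma}

\begin{proof}
First let $j=1$. By a union bound we may fix $Z$, and we may assume that $|\cF-Z|\ge\delta n^k$. Let $C$ be a large constant. Put each copy in $\cG$ into a set $T$ independently with probability $C/n$. Let $\cG':=\cG\setminus T$ and $\phi'(Y):=\Phi(\cG'-Y)$.

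Let $L^-$ and $L^+$ consist of the $\lceil\delta n^k/2\rceil$ edges $f\in\cF-Z$ with the smallest and the largest values of $\phi'(Z\cup f)$, respectively. Ties are broken by a fixed order. Put $\lambda:=Cc\delta/4$. Let $\cE$ be the event that, for at least one of the two signs, $T$ contains fewer than $\lambda D$ copies of edges of $L^\pm$.

Under $\PP$, the Poisson processes $T$ and $\cG'$ are independent. Given $\cG'$, the two numbers of copies in question are Poisson with mean at least $2\lambda D$. Also, given $\cG'$ with its owners and times, $\cE$ is decreasing in $T$ while $\cL$ is increasing. So by Harris's inequality,
\begin{equation}\label{eq:E}
\QQ[\cE]\le2e^{-\lambda D/4}\le2n^{-\lambda\alpha/4}.
\end{equation}
Now fix a $D$-tame outcome $\cG$ for which (i) or (ii) fails for some large $X$. We show that $\cE$ holds with probability $1-o(1)$ over the choice of $T$.

Suppose that (i) fails. Since $\phi'\le\phi$, every $f\in L^-$ satisfies $\phi'(Z\cup f)<D^{-1-\delta}X$. By Lemma~\ref{lem:entropy}(i), all but $o(Dn)$ copies $e$ in $\cG-Z$ have $\phi(Z\cup e)\ge X/(2D)$. For each such $e$, Lemma~\ref{lem:entropy}(ii) shows that with probability $1-o(1)$,
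\[
\phi'(Z\cup e)\ge e^{-C}X/(2D)\ge D^{-1-\delta}X.
\]
This event is independent of whether $e\in T$. So the expected number of copies in $T$ of edges of $L^-$ is $(C/n)\cdot o(Dn)=o(D)$, and $\cE$ holds a.a.s.

Suppose that (ii) fails. By Lemma~\ref{lem:entropy}(ii) and Markov's inequality, a.a.s.\ at least $\delta n^k/2$ edges $f\in\cF-Z$ satisfy $\phi'(Z\cup f)\ge e^{-C}X$. Then all edges of $L^+$ do. If $\cE$ did not hold, then counting the perfect matchings of $\cG-Z$ with exactly one copy in $T$ would give $\phi(Z)\ge\lambda De^{-C}X\ge D^{1-\delta}X$. This contradicts the failure of (ii).

By \eqref{eq:E}, the $\QQ$-probability that $\cG$ is tame and (i) or (ii) fails is thus at most $3n^{-\lambda\alpha/4}$. Since $C$ is arbitrary, the case $j=1$ follows.

For $j\ge2$ we use the cases $1$ and $j-1$, with parameters $b+k$, $\delta/2$ and $2\eta$. For (i), apply the case $1$ to $Z$, and then the case $j-1$ to $Z\cup f$ for each non-exceptional edge $f$. For (ii), at least $\delta n^k/2$ edges $f$ are the first edge of at least $\delta n^{k(j-1)}/2$ of the given matchings. Apply the case $j-1$ to each such $Z\cup f$, and then the case $1$ to $Z$.
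\end{proof}

\begin{lemma}\label{lem:heavy}
W.v.h.p.\ every edge $Z\in\cF$ for which $\phi(Z)$ is large satisfies $\phi(Z)\le D^{-1/2}\Phi(\cG)$.
\end{lemma}

\begin{proof}
Fix $Z=\{z_1,\dots,z_k\}\in\cF$ and a small $\delta>0$. Call a balanced set $S\subseteq V\setminus Z$ of size $k(k-1)$ \emph{poor} if
\[
\phi(Z\cup S)<D^{-(k-1)-1/4}\phi(Z).
\]
We claim that w.v.h.p., if $\phi(Z)$ is large, then there are at most $\delta n^{k(k-1)}$ poor sets.

Put $j:=k-1+r$, and apply Lemma~\ref{lem:compare} with $2\eta$ and a sufficiently small $\delta'>0$. Let $X:=D^{-j-\delta'}\phi(Z)$. A poor set $S$ has at least $cn^{kr}/2$ absorbers $M$ avoiding $Z$. Fewer than $\delta'n^{kr}$ of them satisfy $\phi(Z\cup S\cup V(M))\ge X$. Indeed, otherwise part (ii) would give $\phi(Z\cup S)\ge D^{-(k-1)-2\delta'}\phi(Z)$. For each of the other absorbers, $S\cup V(M)$ is the vertex set of a $j$-matching that is exceptional in part (i). Each $j$-matching arises from $O(1)$ pairs $(S,M)$. So there are $O(\delta'n^{kj}/n^{kr})$ poor sets, which proves the claim.

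Let $a:=\lceil\max\{\ell,D^{1-1/(5k)}\}\rceil$. W.v.h.p.\ every $z_i$ owns at least $a$ copies in $\cG$. This is guaranteed by $\cL$ if the maximum is $\ell$. Otherwise $D=\omega(\log n)$, and it follows from the Chernoff bounds and Harris's inequality.

Condition on all owners and times, and on all copies owned by vertices outside $Z$. This determines $\cG-Z$, and hence $\phi(Z)$ and the poor sets. We may assume that $\phi(Z)$ is large, that there are at most $\delta n^{k(k-1)}$ poor sets, and that each $z_i$ owns at least $a$ copies. Index the first $a$ copies owned by $z_i$ by $\mathbb Z_a$. All these copies are independent, and each equals any given edge with probability $O(n^{1-k})$.

Every element of $\mathbb Z_a^k$ selects one copy for each $z_i$. Call it \emph{useful} if these $k$ copies are disjoint and the balanced set obtained from their union by removing $Z$ is not poor. An element fails to be useful with probability at most $K\delta$, where $K$ depends only on $k$ and $c$. Within a coset of the diagonal subgroup of $\mathbb Z_a^k$, these events are independent. Hence the probability that at least half of some coset is not useful is at most
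\[
a^{k-1}2^a(K\delta)^{a/2}\le n^{k^2}(4K\delta)^{\ell/2}.
\]
As $\ell=\Omega(\log n)$, this is below any prescribed power of $n$ once $\delta$ is small. Outside this event,
\[
\Phi(\cG)\ge\tfrac12a^kD^{-(k-1)-1/4}\phi(Z)\ge D^{1/2}\phi(Z).\qedhere
\]
\end{proof}

\subsection{Deleting edges}

\begin{proof}[Proof of Theorem~\ref{thm:out}]
Let $\cG^m$ consist of the first $m$ copies to arrive. Under $\PP$ these are independent samples from $\pi$. Put $m_0:=\lfloor D_0N/2\rfloor$ and $m_1:=\lfloor D_1N/2\rfloor$.

The multiplicity of $e$ in $\cG^{m_1}$ is binomial with mean $m_1x_e/N=\Omega(n)$. If $\theta\to0$ slowly enough, then with $\PP$-probability $1-o(\PP[\cL])$ every multiplicity is at least $1-\theta$ times its mean. So by Lemma~\ref{lem:count}, $\QQ$-a.a.s.
\begin{equation}\label{eq:start}
\Phi(\cG^{m_1})\ge e^{-o(n)}\Psi(m_1/N).
\end{equation}

Call $m$ \emph{good} if $\Phi(\cG^m)>0$ and each copy lies in at most a fraction $b_m:=2\sqrt{N/m}$ of the perfect matchings of $\cG^m$. Put $Y_m:=\log(\Phi(\cG^m)/\Phi(\cG^{m-1}))$ if $m$ is good, and $Y_m:=0$ otherwise.

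We expose the process backwards under $\PP$. Given the multiset $\cG^m$ and all later copies, the $m$th copy is uniform in $\cG^m$. If $m$ is good, the fraction $\xi$ of perfect matchings containing this copy has conditional mean $N/m$ and is at most $b_m$. So for $m_0<m\le m_1$, the conditional mean of $e^{Y_m}=1/(1-\xi)$ is at most $\exp((1+2b_m)N/m)$. Thus
\[
\exp\sum_{i=m+1}^{m_1}\big(Y_i-(1+2b_i)N/i\big)
\]
is a supermartingale as $m$ decreases from $m_1$ to $m_0$. By the maximal inequality, it stays below $e^{\eta n/2}$ with $\PP$-probability at least $1-e^{-\eta n/2}$. We let $\eta\to0$ so slowly that $e^{-\eta n/2}=o(\PP[\cL])$. Note that
\[
\sum_{i=m+1}^{m_1}(1+2b_i)N/i\le N\log(m_1/m)+O(n/\sqrt{D_0}).
\]
Together with \eqref{eq:start}, this shows that $\QQ$-a.a.s., for all $m_0\le m\le m_1$,
\begin{equation}\label{eq:track}
\text{if all $i\in(m,m_1]$ are good, then }\Phi(\cG^m)\ge e^{-\eta n/2-o(n)}\Psi(m/N).
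\end{equation}
The term $o(n)$ does not depend on $\eta$.

Consider the polynomially many times $D\in(D_0+n^{-2k}\mathbb Z)\cap[D_0,D_1]$. By a union bound, $\QQ$-a.a.s.\ at each of them $\cG_D$ is tame and satisfies Lemma~\ref{lem:heavy}. The arrivals after $D_0$ are independent of $\cL$, and a.a.s.\ no two of them in $[D_0,D_1]$ are within $n^{-2k}$ of each other. So every $\cG^m$ with $|\cG_{D_0}|\le m\le m_1$ equals $\cG_D$ for one of these times, and $m=(1\pm\eps_n)DN$.

We show by downward induction that all these $m$ are good. If all $i\in(m,m_1]$ are good and $\eta\to0$ slowly enough, then $D^{-1/2}\Phi(\cG_D)$ is large by \eqref{eq:track}. Hence every $Z\in\cF$ satisfies $\phi(Z)\le D^{-1/2}\Phi(\cG_D)$: this is trivial if $\phi(Z)$ is not large, and is Lemma~\ref{lem:heavy} otherwise. So $m$ is good. In particular, $\Phi(\cG_{D_0})>0$.
\end{proof}

\section{Hosts in Dirac hypergraphs}\label{sec:structure}

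From now on, $\cH$ satisfies $\delta_d(\cH)\ge m_d(k,n)$, and we put $h:=\delta_d(\cH)-m_d(k,n)+1$. By \eqref{eq:lower} and averaging, every link has density at least $1/2-o(1)$.

\subsection{Absorbers}

Given a $k$-graph, let
\[
\kappa(u,v):=|L(u)\cap L(v)|\Big/\binom n{k-1},\qquad\Lambda(u,v):=\EE\big[\kappa(u,w)\kappa(w,w')\kappa(w',v)\big],
\]
where $w,w'$ are independent uniform vertices. The next lemma is a standard reachability argument, as in~\cite{Han,LM}.

\begin{lemma}\label{lem:absorb}
Let $\cF$ be a $k$-graph.
\begin{enumerate}[label=\upshape(\roman*)]
\item If $\Lambda(u,v)=\Omega(1)$ for all $u,v$, then $\cF$ satisfies {\upshape(H3)} for the trivial rule.
\item Consider a parity rule with $|A|=(1/2+o(1))n$, or a space rule with $|A|=(1/k+o(1))n$. If $\cF$ consists of all but $o(n^k)$ of the balanced $k$-sets and $\delta_1(\cF)=\Omega(n^{k-1})$, then $\cF$ is a host, with all weights equal.
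\end{enumerate}
\end{lemma}

\begin{proof}
In (ii), every vertex lies in $(\theta+o(1))\binom n{k-1}$ balanced $k$-sets, where $\theta=1/2$ or $\theta=(1-1/k)^{k-1}$. So the weights $1/(\theta\binom n{k-1})$ satisfy (H1) and (H2). The links of the vertices of one class lie in a common family, and almost all of these links contain almost all of the family. Thus in both (i) and (ii), $\Lambda(u,v)=\Omega(1)$ whenever $u,v$ are in the same class.

For such $u,v$, there are $\Omega(n^{3k-1})$ \emph{connectors}. These are sets $Q$ of size $3k-1$ such that $Q\cup\{u\}$ and $Q\cup\{v\}$ both span perfect matchings. To obtain one, take $w,w'$ together with disjoint sets from $L(u)\cap L(w)$, $L(w)\cap L(w')$ and $L(w')\cap L(v)$.

Let $Z$ be balanced with $|Z|=kj\le k^2$. We choose matchings $M^+$ and $M^-$ of bounded size, disjoint from each other and from $Z$, so that $V(M^+)$ and $Z\cup V(M^-)$ have equally many vertices in each class. For the trivial rule or a space rule, let $M^+$ be any $j$ edges and $M^-$ be empty. For a parity rule, write $|Z\cap A|=ij+2a$, and let the \emph{type} of $e$ be $|e\cap A|$. Put $j$ edges of type $i$ into $M^+$. If $a\ge0$, add $a$ edges of type $i+2$ to $M^+$ and $a$ edges of type $i$ to $M^-$. If $a<0$, add $|a|$ edges of type $i$ to $M^+$ and $|a|$ edges of type $i+2$ to $M^-$. There are $\Omega(n^k)$ choices for each edge.

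Pair the vertices of $Z\cup V(M^-)$ with those of $V(M^+)$ within classes, and choose disjoint connectors for the pairs. Let $R$ be the union of $V(M^+)$, $V(M^-)$ and the connectors. Then $R$ spans a perfect matching that contains $M^-$, and $R\cup Z$ spans one that contains $M^+$. There are $\Omega(n^{|R|})$ such sets $R$. Adding arbitrary disjoint edges brings them to a size $kr$ that does not depend on $Z$.
\end{proof}

The following dichotomy is in the spirit of~\cite{RRS,TZ}.

\begin{lemma}\label{lem:parity}
Along a subsequence, either $\Lambda(u,v)=\Omega(1)$ in $\cH$ for all $u,v$, or $\cH$ contains all but $o(n^k)$ of the balanced $k$-sets of a parity rule with $|A|=(1/2+o(1))n$.
\end{lemma}

\begin{proof}
If $\kappa(u,w)=o(1)$, then $L(w)$ has density $1/2+o(1)$ and differs from the complement of $L(u)$ in $o(n^{k-1})$ sets.

Call a partition $(A,B)$ \emph{homogeneous} if all but $o(n)$ vertices have a link that is within $o(n^{k-1})$ sets of a family of density $1/2+o(1)$ depending only on their class. Given such a partition, take a random $k$-tuple of vertices and resample its entries one at a time within their classes. Each step changes membership in $\cH$ with probability $o(1)$. So for some $I\subseteq\{0,\dots,k\}$, the $k$-graph $\cH$ differs in $o(n^k)$ edges from $\{e:|e\cap A|\in I\}$. As $\cH$ has density $1/2+o(1)$, both classes have size $\Omega(n)$.

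In particular, $\EE\kappa(u,w)=\Omega(1)$ for all $u$, since otherwise $(V,\varnothing)$ would be homogeneous along a subsequence.

Now suppose that $\Lambda(u,v)=o(1)$ for some $u,v$. For fixed $\delta>0$, let $U$ be the set of $w$ with $\kappa(u,w),\kappa(w,v)\ge\delta$. By the Cauchy--Schwarz inequality, the average of $\kappa$ on $U\times U$ is at least $1/4-o(1)$. Hence $|U|=o(n)$. It follows that $A:=\{w:\kappa(w,v)\le\kappa(u,w)\}$ and its complement form a homogeneous partition. Let $I$ be as above.

If $I$ contains two consecutive integers, then $\kappa(w,w')=\Omega(1)$ for all but $o(n^2)$ pairs. Since $\EE\kappa(u,w)$ and $\EE\kappa(w',v)$ are $\Omega(1)$, this gives $\Lambda(u,v)=\Omega(1)$, a contradiction. So typical links of the two classes are almost disjoint, and hence almost complementary. Thus $I$ contains exactly one of any two consecutive integers in $\{0,\dots,k\}$, that is, $I$ is a parity class. Typical links then have density $(1\pm(1-2|A|/n)^{k-1})/2+o(1)$, which forces $|A|=(1/2+o(1))n$.
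\end{proof}

\subsection{Weights}

The link between fractional matchings and Feige's inequality comes from~\cite{AFHRRS,FJ}. A related stability statement is used in~\cite{HLWY}.

\begin{lemma}\label{lem:weights}
Along a subsequence, one of the following holds.
\begin{enumerate}[label=\upshape(\roman*)]
\item There are weights $x_e=\Theta(n^{1-k})$ on the edges of $\cH$ with $x(v)=1$ for all $v$.
\item We have $d\le k-2$, and some set $B_0$ of size $(1-1/k+o(1))n$ spans $o(n^k)$ edges.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that (i) holds along no subsequence. Then for some $c=c(n)\to0$, no weights in $[cn^{1-k},c^{-1}n^{1-k}]$ give $x(v)=1$ for all $v$. By hyperplane separation, there is $z\in\mathbb R^V$ with $\sum_v|z_v|=n$ and
\[
\sum_vz_v<n^{1-k}\sum_{e\in\cH}\big(c\,z(e)^+-c^{-1}z(e)^-\big),\qquad\text{where }z(e):=\sum_{v\in e}z_v.
\]
Since $\sum_ez(e)^+\le n^k$, we obtain
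\begin{equation}\label{eq:dual}
\sum_vz_v\le o(n),\qquad\sum_{e\in\cH}z(e)^-=o(n^k).
\end{equation}
At most $n/R$ vertices have $|z_v|>R$. So for a large constant $R$, every vertex $v$ lies in $\Omega(n^{k-1})$ edges whose other vertices $w$ all have $|z_w|\le R$. If $z_v<-2kR$, these edges satisfy $z(e)^-\ge|z_v|/2$, and different such $v$ give different edges. By \eqref{eq:dual}, the sum of $|z_v|$ over these vertices is $o(n)$.

Along a subsequence, the value of $z$ at a uniform vertex converges in distribution to a variable $\zeta$. By the previous paragraph, $\zeta\ge-2kR$ and the negative parts are uniformly integrable. So \eqref{eq:dual} and Fatou's lemma give $\EE\zeta^-\ge1/2$ and $\EE\zeta\le0$. Let $-a<0$ be the minimum of the support of $\zeta$.

Fix $\delta>0$. There are $\Omega(n)$ vertices with $z_v<-a+\delta$, but only $o(n^k)$ edges with $z(e)<-\delta$. So some $d$-set $S$ of such vertices lies in only $o(n^{k-d})$ such edges. All other edges $e\supseteq S$ satisfy $z(e\setminus S)\ge da-(d+1)\delta$. Let $n\to\infty$ and then $\delta\to0$. By \eqref{eq:lower}, independent copies $\zeta_i$ of $\zeta$ satisfy
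\[
\PP[\zeta_1+\dots+\zeta_{k-d}\ge da]\ge\max\{1/2,\sigma\}.
\]
Apply Theorem~\ref{thm:feige} to $X_i:=1+\zeta_i/a$. We get $\sigma\ge1/2$, so $d\le k-2$, and equality holds in that theorem. By Lemma~\ref{lem:equality}, $\zeta=-a$ with probability $1-1/k$, and $\zeta>0$ otherwise. By \eqref{eq:dual}, the set $B_0:=\{v:z_v<-a/2\}$ is as required.
\end{proof}

\subsection{The three cases}

\begin{lemma}\label{lem:cases}
Along a subsequence, there is a rule for which the balanced edges of $\cH$ form a host $\cF$ on $V$, and one of the following holds.
\begin{enumerate}
\item[\upshape(N)] The rule is trivial.
\item[\upshape(P)] The rule is a parity rule. If $V$ is not balanced, then $|\cH\setminus\cF|=\Omega(hn^d)$.
\item[\upshape(S)] The rule is a space rule, $d\le k-2$, and $s:=n/k-|A|=o(n)$. The constant $c$ in {\upshape(H1)} and {\upshape(H2)} depends only on $k$. There are $\Omega(n^k)$ edges with exactly two vertices in $A$. The $k$-graph $\cJ:=\cH[B]$ has maximum degree at most $2\eps_0n^{k-1}$, and
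\begin{equation}\label{eq:J}
|\cJ|\ge\begin{cases}c_0\big(hn^d+(s-1)n^{k-1}\big)&\text{if }s\ge1,\\ c_0hn^d-O\big((|s|+1)n^{k-1}\big)&\text{if }s\le0.\end{cases}
\end{equation}
Here $c_0,\eps_0>0$ depend only on $k$, and $\eps_0\le c_0/(32k)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that Lemma~\ref{lem:weights}(i) holds, and apply Lemma~\ref{lem:parity}. Its first outcome gives (N), by Lemma~\ref{lem:absorb}(i).

In the second outcome, move to the other class every vertex that lies in fewer than $\frac15\binom n{k-1}$ balanced edges. Only $o(n)$ vertices move, and afterwards every vertex lies in $\Omega(n^{k-1})$ balanced edges. So Lemma~\ref{lem:absorb}(ii) applies. If $V$ is not balanced, then the balanced $k$-sets form a parity barrier, whose minimum $d$-degree is at most $m_d(k,n)-1$. The degree of a $d$-set $S$ in this barrier depends only on $|S\cap A|$, so $\Omega(n^d)$ sets attain the minimum. Each of them lies in at least $h$ edges of $\cH\setminus\cF$. This gives (P).

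Now suppose that Lemma~\ref{lem:weights}(ii) holds. A $d$-set in $B_0$ lies in $(\sigma+o(1))\binom n{k-d}$ sets of size $k$ that are not contained in $B_0$. Summing \eqref{eq:lower} over these $d$-sets, we see that $\cH$ contains all but $o(n^k)$ of the $k$-sets with between $1$ and $k-d$ vertices outside $B_0$. Recall that $k-d\ge2$.

For a small constant $\eps_0$, let $A$ consist of the vertices whose link has at least $\eps_0n^{k-1}$ sets inside $B_0$. Then $B=V\setminus A$ differs from $B_0$ in $o(n)$ vertices. This gives the bound on the maximum degree of $\cJ$, the number of edges with two vertices in $A$, and $\deg_{\cF}(v)\ge\eps_0n^{k-1}/2$ for $v\in A$. The proportion of $(k-1)$-sets with at least two vertices in $A$ is $1-2(1-1/k)^{k-1}+o(1)<0.27$. Hence $\deg_\cF(v)\ge\frac15\binom n{k-1}$ for $v\in B$. So Lemma~\ref{lem:absorb}(ii) applies, and $c$ depends only on $k$ and $\eps_0$.

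Finally, by \eqref{eq:space}, every $d$-set in $B$ has degree in $\cJ$ at least
\[
h+\binom{n-n/k+s-d}{k-d}-\binom{n-n/k+1-d}{k-d}.
\]
Summing over these sets gives \eqref{eq:J}, with $c_0$ independent of $\eps_0$. We choose $\eps_0$ after $c_0$.
\end{proof}

\section{Proofs of Theorems~\ref{thm:iso}, \ref{thm:main}, and~\ref{thm:tradeoff}}\label{sec:process}

Let $\cF$ be the host given by Lemma~\ref{lem:cases}. We run the process in continuous time. Each edge of $\cH$ has an independent Poisson process of arrivals of rate $1$, and $\cH(t)$ is the set of edges with an arrival by time $t$. The edges appear in uniformly random order, and $\cH(t)$ has the law of $\cH_p$ with $p=1-e^{-t}$. We measure all hitting times on this scale.

Each arrival of an edge $e\in\cF$ independently receives at most one \emph{owner}, which is any given $v\in e$ with probability $cn^{k-1}x_e/k$. Define $t_0$ and $t_1$ by
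\[
\sum_ve^{-t_0\deg_\cH(v)}=\log n,\qquad t_1:=\frac{20\log n}{c^2n^{k-1}}.
\]
Since $c^2n^{k-1}\le\deg_\cF(v)\le\deg_\cH(v)\le n^{k-1}$, we have $\log n/(2n^{k-1})\le t_0<t_1$.

Put $\ell:=c^2\log n/(4k)$ and $\rho:=c^2/(16k)$. The numbers of arrivals by time $t_0$ owned by the various vertices are independent Poisson variables with means at least $2\ell$. Let $W$ be the set of vertices that own fewer than $\ell$ of them. Then $\PP[v\in W]\le n^{-\rho}$, so a.a.s.\ $|W|\le n^{1-\rho}\log n$.

\subsection{Vertices of low degree}

By Harris's inequality, for distinct edges $e_1,\dots,e_j$ and distinct vertices $v_1,\dots,v_i$,
\begin{equation}\label{eq:first}
\PP[e_1,\dots,e_j\in\cH(t_1)\text{ and }v_1,\dots,v_i\in W]\le t_1^jn^{-\rho i}.
\end{equation}
A connected $k$-graph with $j$ edges has at most $(k-1)j+1$ vertices, and at most $(k-1)j$ if it contains a cycle.

\begin{lemma}\label{lem:cover}
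A.a.s.\ $t_0<\tiso<t_1$, and there are matchings $M_1\subseteq\cH(\tiso)$ and $M_2\subseteq\cF\cap\cH(t_1)$, each of which covers $W$ and has only edges that meet $W$.
\end{lemma}

\begin{proof}
The number of isolated vertices in $\cH(t_0)$ has mean $\log n$. Two vertices share $O(n^{k-2})$ edges of $\cH$, so the probability that both are isolated is $1+o(1)$ times the product of the individual probabilities. By Chebyshev's inequality, a.a.s.\ $\tiso>t_0$. By the Chernoff bounds, a.a.s.\ every vertex has degree at least $\log n$ in $\cF\cap\cH(t_1)$, so $\tiso<t_1$.

Put $K:=\lceil2/\rho\rceil$. Call a vertex \emph{tiny} if its degree in $\cH(t_0)$ is at most $2kK$. We claim that a.a.s.\ in $\cH(t_1)$
\begin{enumerate}[label=(\alph*)]
\item every pair of vertices lies in at most two edges,
\item every vertex has at most $K$ vertices of $W$ within distance two, and
\item no two tiny vertices are within distance two.
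\end{enumerate}
Indeed, (a) fails with probability at most $n^2(n^{k-2}t_1)^3=o(1)$. If (b) fails, there is a connected subgraph with $O(1)$ edges and $K+1$ vertices of $W$. By \eqref{eq:first}, this has probability at most $n^{1-\rho(K+1)+o(1)}=o(1)$.

For (c), two vertices $u,v$ are both tiny with probability at most $n^{o(1)}e^{-t_0\deg_\cH(u)-t_0\deg_\cH(v)}$. They are joined by $O(n^{(k-1)j-1})$ potential paths with $j\le2$ edges. So by Harris's inequality and the definition of $t_0$, (c) fails with probability at most $n^{-1+o(1)}$.

To construct $M_1$, first choose an edge of $\cH(\tiso)$ at each tiny vertex of $W$. These edges are disjoint by (c). Then cover the remaining vertices of $W$ one at a time. If $v$ is still uncovered, then by (a) and (b) at most $2kK$ edges at $v$ meet the edges already chosen, so some edge is available. The same greedy procedure in $\cF\cap\cH(t_1)$ gives $M_2$.
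\end{proof}

Call an edge \emph{remote} if it is disjoint from $W$ and from all edges of $\cH(t_1)$ that meet $W$. A remote edge is disjoint from $M_1$ and $M_2$. The set $W$ depends only on the arrivals in $\cF$. So, as in \eqref{eq:first}, an edge $f\in\cH\setminus\cF$ satisfies
\begin{equation}\label{eq:remote}
\PP[f\text{ is not remote}\mid\text{the arrivals of }f]\le n^{-\rho+o(1)}.
\end{equation}
The same bound holds if $f$ is the first edge to arrive from a fixed non-empty subset of $\cH\setminus\cF$. Indeed, conditioning on $f$ and its arrival time only makes the other edges of that subset less likely to lie in $\cH(t_1)$.

\subsection{Completing a small matching}

Put $n_*:=n^{1-\rho/2}$ in cases (N) and (P), and $n_*:=n^{1-\rho/2}+2|s|$ in case (S). Thus $n_*=o(n)$.

\begin{definition}[Starter]
A matching $M$ is a \emph{starter} if it covers $W$, it has at most $n_*$ edges, the set $V\setminus V(M)$ is balanced, and every edge of $M$ meets $W$ or lies outside $\cF$. Let $\tst$ be the first time $t$ at which $\cH(t)$ contains a starter.
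\end{definition}

\begin{lemma}\label{lem:complete}
A.a.s.\ $\tpm\le\max\{t_0,\tst\}$.
\end{lemma}

\begin{proof}
We use the following fact twice. Suppose that $\Omega(\log n)$ edges are drawn independently from $\pi_v$, and $U\not\ni v$ is a fixed set of $o(n)$ vertices. Each edge meets $U$ with probability $o(1)$, so the probability that half of them do is $n^{-\omega(1)}$.

First reveal all arrivals without an owner, and the times and owners of the other arrivals. This determines $W$. The edges of the owned arrivals remain independent, with laws $\pi_v$. Next reveal which owned arrivals meet $W$, together with their edges. A.a.s.\ every $v\notin W$ still owns at least $\ell/2$ unrevealed arrivals by time $t_0$. Their edges are independent, with law $\pi_v$ conditioned on avoiding $W$.

The revealed information determines $\tst$. If $\tst<\infty$, use it to choose a starter $M\subseteq\cH(\tst)$. Now reveal which of the remaining arrivals meet $V(M)$. A.a.s.\ every $v\notin V(M)$ owns at least $\ell/4$ arrivals by time $t_0$ that avoid $V(M)$. These are independent draws from the distribution $\pi_v$ of the host $\cF-V(M)$, whose vertex set is balanced.

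By Theorem~\ref{thm:out}, they a.a.s.\ contain a perfect matching of $\cF-V(M)$. The error probability is uniform over $M$, because that theorem applies to every sequence of choices.
\end{proof}

\subsection{Finding a starter}

\begin{lemma}\label{lem:starter}
There are $\beta,C>0$, depending only on $k$, such that the following hold.
\begin{enumerate}[label=\upshape(\roman*)]
\item A.a.s.\ $\tst\le\tlin$.
\item If $d=k-1$ or $h\ge n^{k-d-\beta}$, then a.a.s.\ $\tst\le\tiso$.
\item If $t\ge C\log n/n^{k-1}$ and $thn^d\to\infty$, then a.a.s.\ $\max\{t_0,\tst\}\le t$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $\delta_1(\cH)\ge n^{k-1}/(3(k-1)!)$, a.a.s.\ $t_0<\tiso\le4(k-1)!\log n/n^{k-1}$. So all three statements hold whenever $\tst\le\tiso$ a.a.s. Let $M_1$ and $M_2$ be given by Lemma~\ref{lem:cover}.

\medskip\noindent\textbf{Case (N).} Here $M_1$ is a starter, so $\tst\le\tiso$.

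\medskip\noindent\textbf{Case (P).} Let $f$ be the first edge of $\cH\setminus\cF$ to arrive, and let $\tau_f$ be its arrival time. Put $\tau_f:=\infty$ if $\cH=\cF$. A.a.s.\ $f$ is remote if it exists. As $f$ is not balanced, one of $M_1$ and $M_1\cup\{f\}$ is then a starter. Thus $\tst\le\max\{\tiso,\tau_f\}$.

Suppose that $V$ is balanced. If $\tau_f>\tiso$, then $M_1\subseteq\cF$, and $M_1$ is a starter. So $\tst\le\tiso$ in any event.

Suppose that $V$ is not balanced. An integer solution of \eqref{eq:system} supported on $\cF$ would give
\[
|A|=\sum_ey_e|e\cap A|\equiv i\sum_ey_e=in/k\pmod2,
\]
which is false. Hence $\tau_f\le\tlin$, and (i) follows. Moreover, $\tau_f$ is exponential with rate $\Omega(hn^d)$. This gives (iii). Under the assumption of (ii) with $\beta<1$, the rate is $\Omega(n^{k-1})$. Then a.a.s.\ $\tau_f<t_0$, which gives (ii).

\medskip\noindent\textbf{Case (S).} Here $c$ and $\rho$ depend only on $k$. Define the \emph{gain} of an edge to be $g(e):=1-|e\cap A|$, and extend $g$ additively to matchings. Edges of $\cJ$ have gain $1$, edges of $\cF$ have gain $0$, and all other edges have negative gain. The set $V\setminus V(M)$ is balanced exactly when $g(M)=s$. Likewise,
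\begin{equation}\label{eq:gain}
\sum_eg(e)y_e=s\quad\text{for every solution $y$ of \eqref{eq:system}.}
\end{equation}

\emph{Step 1: two matchings in $\cH(t_0)$.} Let $\cJ'\subseteq\cH$ have maximum degree at most $\Delta=\Theta(n^{k-1})$, and suppose that $m':=|\cJ'|/(2k\Delta)\ge1$. Build a matching greedily from the arrivals in $\cJ'$. While it has fewer than $m'$ edges, at least half of $\cJ'$ is available. So it reaches size at least $m'$ in expected time at most $2\lceil m'\rceil/|\cJ'|=o(t_0)$.

Applying this to the edges of gain $-1$, we find a.a.s.\ a matching $M_-\subseteq\cH(t_0)$ of $\Omega(n)$ such edges.

Next put $m:=|\cJ|/(4k\eps_0n^{k-1})$. By \eqref{eq:J}, we have $m\ge4s$ if $s\ge2$. By \eqref{eq:remote}, the expected number of edges in $\cJ\cap\cH(t_0)$ that are not remote is at most $t_0|\cJ|n^{-\rho+o(1)}=o(m)$. So if $m\ge1$, then a.a.s.\ there is a matching $M_+\subseteq\cJ\cap\cH(t_0)$ of at least $m/2$ remote edges.

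\emph{Step 2: adequate matchings suffice.} Call a matching $M$ \emph{adequate} if it covers $W$ and $g(M)\ge s$. We claim that for $t\ge t_0$, if $\cH(t)$ contains an adequate matching, then it contains a starter.

Take an inclusion-minimal adequate $M\subseteq\cH(t)$. Its edges that avoid $W$ lie in $\cJ$, and if there is such an edge then $g(M)=s$. Hence $|M|\le|s|+k|W|$ and $0\le g(M)-s\le|s|+|W|$. Both bounds are $o(n)$. So we can add $g(M)-s$ edges of $M_-$ that avoid $M$, and the result is a starter.

\emph{Step 3: times after $t_1$.} If $s\le0$, then $M_2$ is adequate. If $s\ge2$, then $M_2\cup M_+$ is adequate. In both cases $\tst\le t_1$.

If $s=1$, let $f$ be the first edge of $\cJ$ to arrive, and let $\tau_f$ be its arrival time. A.a.s.\ $f$ is remote, so $M_2\cup\{f\}$ is adequate and $\tst\le\max\{t_1,\tau_f\}$. By \eqref{eq:J}, $\tau_f$ is exponential with rate $\Omega(hn^d)$. By \eqref{eq:gain}, $\tau_f\le\tlin$.

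This proves (iii). It also shows that a.a.s.\ $\tst\le\max\{t_1,\tlin\}$.

\emph{Step 4: when there is room to spare.} We have $g(M_1)\ge-k|W|\ge-n^{1-\rho+o(1)}$. If $s\le-n^{1-\rho/2}$, then $M_1$ is adequate. If $|\cJ|\ge n^{k-\rho/2}$, then $m=\Omega(n^{1-\rho/2})$ and $m\ge4s$, so $M_1\cup M_+$ is adequate. In both cases $\tst\le\tiso$.

If $h\ge n^{k-d-\beta}$ with $\beta:=\rho/3$, then one of these two cases occurs, by \eqref{eq:J}. Since $d\le k-2$ in case (S), this proves (ii).

\emph{Step 5: rounding a fractional matching.} It remains to prove (i) when $|\cJ|<n^{k-\rho/2}$, on the event that $\tlin<t_1$. Let $\cR$ consist of the edges of $\cH(t_1)$ that meet $W$ or lie in $\cJ$. We claim that a.a.s.\ $\cR$ contains no cycle.

Fix a connected $k$-graph with $j$ edges, of which $i$ disjoint ones are marked. Consider its copies in $\cH(t_1)$ whose marked edges lie in $\cR$. Each marked edge either contains a vertex of $W$, or is one of the fewer than $n^{k-\rho/2}$ edges of $\cJ$. So by \eqref{eq:first}, the expected number of such copies is at most $n^{1-i\rho/2+o(1)}$. It is at most $n^{-i\rho/2+o(1)}$ if the $k$-graph contains a cycle.

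Put $i_0:=\lceil4/\rho\rceil$. The second bound, with $i=1$, excludes cycles of $\cR$ with at most $2i_0$ edges. In a shortest cycle with more edges, non-consecutive edges are disjoint. So $2i_0-1$ consecutive edges form a connected $k$-graph with $i_0$ disjoint edges of $\cR$, which the first bound excludes. This proves the claim.

Every square submatrix of the incidence matrix of $\cR$ now has a row or a column with at most one non-zero entry. Hence this matrix is totally unimodular.

Let $y\ge0$ solve \eqref{eq:system} for $\cH(\tlin)$, and restrict $y$ to $\cR$. The discarded edges avoid $W$ and have gain at most $0$. So the restriction is a fractional matching in $\cR\cap\cH(\tlin)$ that gives weight $1$ to every vertex of $W$. By \eqref{eq:gain}, its gain is at least $s$. By total unimodularity, it is a convex combination of matchings in $\cR\cap\cH(\tlin)$ that cover $W$. One of them is adequate, so $\tst\le\tlin$ by Step 2.
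\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:iso}, \ref{thm:main}, and~\ref{thm:tradeoff}]
By Lemma~\ref{lem:cover}, a.a.s.\ $t_0<\tiso\le\tlin\le\tpm$. Combine Lemma~\ref{lem:complete} with Lemma~\ref{lem:starter}. Part (i) gives Theorem~\ref{thm:main}, and part (ii) gives Theorem~\ref{thm:iso}. Part (iii), with $t=p$, gives Theorem~\ref{thm:tradeoff}, because $1-e^{-p}\le p$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:prob}]
By Theorem~\ref{thm:iso}, it suffices to estimate the probability that $\cH_p$ has no isolated vertex. Put $\lambda:=\sum_v(1-p)^{\deg(v)}$. By passing to a subsequence and using monotonicity in $p$, we may assume that $\lambda$ tends to a limit in $(0,\infty)$. Then $p=\Theta(\log n/n^{k-1})$, and every term of the sum is $o(1)$.

Two vertices share $O(n^{k-2})$ edges. So for fixed $j$, distinct vertices $v_1,\dots,v_j$ are all isolated with probability $(1+o(1))\prod_i(1-p)^{\deg(v_i)}$. The $j$th factorial moment of the number of isolated vertices is therefore $\lambda^j+o(1)$. Hence this number is asymptotically Poisson, and it is zero with probability $e^{-\lambda}+o(1)$.
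\end{proof}

\end{document}
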